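# Weyl groups and a Torelli theorem for multiplicative symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wild character varieties and multiplicative quiver varieties come in families over algebraic tori, and in many cases explicit constructions give Weyl group isomorphisms between their members. We show that the torus, the family and a Weyl group acting on it are determined by a single member, viewed as an abstract affine symplectic variety. More generally, every affine variety with symplectic singularities whose form comes from $K_2$ and whose Poisson bracket is quadratic lies in a canonical algebraic family over a torus. The period map of this family is the logarithm, every symplectic isomorphism between fibres extends to the families, and every crepant divisor gives a reflection isomorphism. This is a multiplicative counterpart of Namikawa's theory of conical symplectic singularities. It applies to the generic wild character varieties of any reductive group and to the generic multiplicative quiver varieties of any coloured graph.

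## 1. Introduction

Nakajima quiver varieties depend on a parameter in a vector space, and reflections of the parameter lead to isomorphic varieties. Namikawa [Na1, Na2] found an explanation that does not mention quivers. A conical symplectic singularity determines a vector space, a family of symplectic varieties over it and a Weyl group acting on the family. The family is first constructed formally, and the contracting $\mathbb C^*$-action then makes it algebraic.

Boalch [B2] developed the multiplicative side. He attached varieties $\mathcal M(\Gamma,q,d)$ to coloured graphs, with $q$ in a torus, and identified those of supernova graphs with wild character varieties. For these he constructed reflection isomorphisms by explicit quasi-Hamiltonian computations, with the stated aim of understanding the isomorphisms between wild character varieties. The method is special to general linear groups. Namikawa's method is not available either: there is no contracting action, and the periods are transcendental functions of $q$.

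This article gives a general theory in the multiplicative case. The contracting action is replaced by the logarithmic behaviour of the symplectic form at infinity. The main step is a theorem of good reduction: a family of such varieties can be filled in wherever its periods stay finite.

In dimension two the results correspond to the Torelli theorem and the universal families of Looijenga pairs, due to Gross–Hacking–Keel [GHK]. The compact analogue is Verbitsky's theorem [Ve], together with Markman's reflections [Ma]. In higher dimensions there is a local Torelli theorem for normal crossings log symplectic manifolds [MPS], and a generic Torelli theorem for certain log Calabi–Yau threefolds [Lu]. We assume neither a smooth compactification nor a toric model, and the isomorphisms we consider need not extend to any compactification. The formal starting point is Kaledin's twistor deformation [Ka1].

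### 1.1. Statement of main results

Let $F\supset\mathbb C$ be a field. A form in $\Omega^2_{F/\mathbb C}$ will be called *symbolic* if it is a $\mathbb Q$-linear combination of forms $d\log f\wedge d\log g$, that is, if it comes from $K_2(F)\otimes\mathbb Q$. A normal variety has *symplectic singularities* if its regular locus carries a symplectic form that extends regularly to a resolution.

**Definition 1.1.** A *multiplicative symplectic variety* is an affine variety $(X,\omega)$ with symplectic singularities such that:

- **(M1)** $\omega$ is symbolic;
- **(M2)** $\mathcal O(X)$ has an exhaustive algebra filtration $\mathbb C=\mathcal F_0\subset\mathcal F_1\subset\cdots$ with finitely generated Rees algebra, and $\{\mathcal F_a,\mathcal F_b\}\subset\mathcal F_{a+b}$.

Let $\widetilde X\to X$ be a $\mathbb Q$-factorial terminalisation, so $\widetilde X=X$ if $X$ is smooth. Put $P(X)=\operatorname{Cl}(\widetilde X)\otimes\mathbb Q$. This is independent of the choice of $\widetilde X$, and it will turn out to be a subspace of $H^2(\widetilde X^{\rm reg},\mathbb Q)$. All isomorphisms below are algebraic and symplectic.

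**Theorem 1.2.** *Let $X$ be a multiplicative symplectic variety. There is an algebraic torus $T$ with rational cocharacter space $P(X)$, and a flat affine family $\mathcal X\to T$ of multiplicative symplectic varieties with fibre $X$ at $1$. The family has a locally trivial simultaneous $\mathbb Q$-factorial terminalisation, and its general fibre is $\mathbb Q$-factorial and terminal. For $\lambda\in P(X)\otimes\mathbb C$, the fibre $X(\lambda)$ over $\exp\lambda$ has period class*
$$[\omega_{X(\lambda)}]=[\omega_X]+2\pi i\,\lambda ,$$
*under parallel transport along the path $\exp(\tau\lambda)$, $0\le\tau\le1$.*

In particular the period map is onto. The next theorem says that the family is canonical and complete.

**Theorem 1.3.**

1. *Let $X,X'$ be multiplicative symplectic varieties. After passing to isogenous tori, every isomorphism $\varphi:X(\lambda)\to X'(\lambda')$ extends to an isomorphism of the two families. Thus $X(\lambda+\nu)\cong X'(\lambda'+\varphi_*\nu)$ for all $\nu$.*
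2. *Suppose that $X$ and $X'$ are joined by a path in a locally trivial family of positive models (the log Calabi–Yau compactifications of §2). Then $[\omega_{X'}]-[\omega_X]=2\pi i\lambda$ along this path for some $\lambda\in P(X)\otimes\mathbb C$, and $X'\cong X(\lambda)$. In particular, if the periods agree then $X'\cong X$.*

**Theorem 1.4.** *For each exceptional prime divisor $E$ of $\widetilde X\to X$ there is a reflection $s_E$ of $P(X)$, with $s_E(E)=-E$, such that $s_E^*\mathcal X\cong\mathcal X$ after an isogeny. Hence*
$$X(\lambda)\cong X(w\lambda)$$
*for all $\lambda$ and all $w$ in the group generated by the $s_E$.*

The reflection is given by the formula familiar from [Ma, Na2]; see (7.1). What is new is that it acts algebraically and on all parameters.

**Theorem 1.5.** *Let $X$ be an irreducible component, containing a stable point, of one of the following:*

- *a multiplicative quiver variety of any coloured graph [B2];*
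- *a wild character variety [B1] with semisimple conjugacy classes, for any irregular curve and any connected reductive group, equipped with the trace form of a faithful representation.*

*Then $X$ satisfies (M1) and (M2). So Theorems 1.2–1.4 apply whenever $X$ has symplectic singularities, and in particular for generic parameters.*

For a quiver variety with generic $q$, and $\lambda\in\mathbb C^I$ with $\lambda\cdot d=0$, let $c(\lambda)=\sum\lambda_ic_1(V_i)$ be the corresponding tautological class.

**Corollary 1.6.** *Consider two families of multiplicative quiver varieties whose generic members are nonempty and connected. Suppose that $\varphi:\mathcal M(\Gamma,q,d)\to\mathcal M(\Gamma',q',d')$ is an isomorphism for one pair of generic parameters. Then*
$$\mathcal M(\Gamma,qe^{\lambda},d)\cong\mathcal M(\Gamma',q'e^{\lambda'},d')$$
*whenever both new parameters are generic and $\varphi_*c(\lambda)=c(\lambda')$.*

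We do not classify the pairs of graphs for which such a $\varphi$ exists.

### 1.2. Simple examples

The quotient $(\mathbb C^*)^2/\pm1$ is the Cayley cubic, with four nodes. Here $P(X)$ has dimension four, and $\mathcal X$ is the family of Fricke cubic surfaces. The same theorems apply to $(\mathbb C^*)^{2n}/\Gamma$ for any finite subgroup $\Gamma\subset\mathrm{Sp}_{2n}(\mathbb Z)$.

The canonical family of a character variety may be larger than the family obtained by varying its conjugacy classes. For instance the $G_2$ character varieties of [BP] form a two-parameter family of symmetric Fricke cubics, and Theorem 1.2 recovers the two missing parameters.

The article is arranged as follows. Sections 2–4 set up the compactifications, their deformations and their periods. Section 5 proves good reduction. Sections 6 and 7 deduce Theorems 1.2–1.4, and Section 8 treats the examples.

## 2. Logarithmic models

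This section introduces the compactifications we will use. Every algebraically closed field that occurs contains $\mathbb C$ and is abstractly isomorphic to it, so Hodge theory may be used over any of them.

### 2.1. Results from birational geometry

We follow the terminology of [Ko] and use these facts.

- **(Ext)** Let $(Z,B)$ be lc with $B$ reduced. A form that is a section of $\Omega^p(\log B)$ in codimension one is logarithmic on a log resolution. If $Z$ is klt and the form is regular in codimension one, then it is regular on the resolution [GKKP, Theorems 1.4, 1.5].
- **(Link)** Let a dlt pair be projective over a base, with connected fibres and relatively $\mathbb Q$-trivial log canonical class. The lc centres that are minimal among those meeting a given fibre all have the same dimension [Ko, Theorem 4.40].
- **(Exc)** If the log canonical class of a $\mathbb Q$-factorial dlt pair is relatively equivalent, for a projective birational morphism, to an effective exceptional divisor $M$, then a minimal model program contracts exactly $\operatorname{Supp}M$ [Bi, Theorem 1.8].
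- **(Good)** Let a dlt pair be projective over $S$. If it has a good minimal model over an open subset of $S$ whose preimage meets every lc centre, then it has one over $S$ [HX, Theorem 1.1]. This model is reached by a minimal model program with scaling.
- **(Fano)** Call $Z\to S$ of *Fano type* if there is a klt pair $(Z,\Delta)$ with $\Delta$ relatively big and $K_Z+\Delta\sim_{\mathbb Q,S}0$. If $Z$ is $\mathbb Q$-factorial, it is then a relative Mori dream space [BCHM]. So minimal model programs can be run for every divisor, and nef divisors are semiample.

Let $(Z,B)$ be a projective lc pair with $B$ reduced and $K_Z+B\sim0$. A *corner* is a zero-dimensional stratum of a log resolution at which the logarithmic volume form has nonzero residue. Whether there is a corner depends only on the volume form and the function field.

**Lemma 2.1.** *Suppose that $(Z,B)$ has a corner and that $Z$ has rational singularities. Then $Z$ is rationally connected, $H^i(Z,\mathcal O)=0$ for $i>0$, and $\operatorname{Aut}^0(Z,B)$ is a torus. If the pair is dlt, every component of $B$ is rationally connected too.*

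*Proof.* Rational connectedness is [KX, Paragraph 18 and Proposition 19]. It applies to the components of $B$ by adjunction and (Link). The vanishing follows, and it shows that $\operatorname{Aut}^0(Z,B)$ is linear.

An additive subgroup would preserve the volume form and make $Z$ birationally a product $Y\times\mathbb A^1$. An invariant volume form on this product has a double pole at infinity, contradicting log canonicity. A connected linear group without additive subgroups is a torus. ∎

### 2.2. Models and frames

**Definition 2.2.** A *model* is a triple $(Z,B,\omega)$ with the following properties.

- $Z$ is projective, $\mathbb Q$-factorial and klt of dimension $2n$, the divisor $B$ is reduced, and $(Z,B)$ is lc.
- $\omega$ is a closed two-form which, in codimension one, is a nondegenerate section of $\Omega^2(\log B)$.
- The double residues of $\omega$ on a log resolution are rational numbers, and $\omega^n$ has a corner.

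Put $U=Z\setminus B$ and $P=\operatorname{Cl}(U)\otimes\mathbb Q$. The model is *positive* if $U$ is terminal and $B$ is the support of an effective, semiample and big divisor $B^+$.

Write $\widehat Z\to Z$ for the functorial log resolution [Te], and $\widehat B$ for the complement of $U^{\rm reg}$ in it. The inverse of $\omega$ is a Poisson structure on $Z$ whose Hamiltonian fields are tangent to $B$. For a rational function $f$ define the vector field $h_f$ by $\iota_{h_f}\omega=d\log f$.

A positive model is of Fano type: take $\Delta=B-\epsilon B^++\epsilon B'$ with $B'\sim_{\mathbb Q}B^+$ general.

**Lemma 2.3.** *Let $Z$ be a model over an algebraically closed field $k$.*

1. *A logarithmic two-form on $(\widehat Z,\widehat B)$ with zero double residues vanishes.*
2. *The Gysin map $\bigoplus H^1(\widehat B_i)\to H^3(\widehat Z)$ is injective, and $c_1$ identifies $P\otimes k$ with $H^1(\widehat Z,\Omega^1(\log\widehat B))$.*
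3. *The vector fields on $Z$ tangent to $B$ are spanned by the $h_u$ with $u\in\mathcal O(U)^*$.*

*Proof.* Statement (1) says that $F^2\cap W_3=0$ in $H^2(U^{\rm reg})$, so we may pass to a dlt modification. The residue of such a form along a component of $B$ is a holomorphic one-form on a rationally connected variety, hence zero. By (Ext) the form is holomorphic on $\widehat Z$, so it vanishes.

It follows that $\operatorname{Gr}^W_3H^2(U^{\rm reg})=0$, which is the injectivity in (2). Also $W_2=P$, since $H^1(\mathcal O)=H^2(\mathcal O)=0$. This gives the rest of (2).

For (3), contract with $\omega$. This gives a logarithmic one-form on $\widehat Z$, and these are spanned by the $d\log u$. ∎

Line bundles, their trivialisations and their transition functions will always be tensored with $\mathbb Q$. A *marking* of a model is a labelling of the components $B_i$, together with line bundles $L_1,\dots,L_r$ giving a basis of $P$. A *frame* is a corner $p\in\widehat Z$ together with the differentials at $p$ of local equations $x_1,\dots,x_{2n}$ of the components of $\widehat B$ through $p$.

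A marked framed model is *rigid*, meaning that it has no automorphisms. Indeed the automorphisms preserving the marking form a linear algebraic group, which is reductive by Lemma 2.1. Those fixing $p$ therefore act faithfully on $T_p\widehat Z$.

**Lemma 2.4.** *Let $X$ be a multiplicative symplectic variety. Choose finitely many divisorial valuations along which $\omega^n$ has a pole. Then there is a dlt positive model $Z$ such that $U\to X$ is a $\mathbb Q$-factorial terminalisation and the chosen valuations are components of $B$.*

*Proof.* The Rees algebra $\bigoplus\mathcal F_a\hbar^a$ is a graded Poisson algebra in which $\hbar$ is central. So is its normalisation [Ka2]. The Proj of the normalisation is a Poisson compactification $\overline X$, whose boundary supports an ample divisor.

Minimal primes over $(\hbar)$ are Poisson ideals, so Hamiltonian fields are tangent to the boundary. Hence $\omega^n$ has a pole along every boundary component. By (M1), $\omega$ is logarithmic with rational double residues, so these poles are simple. (Su [Su] uses the same Poisson criterion for tame character varieties.)

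Take a log resolution of $\overline X$ on which the chosen valuations appear, and let $\Delta$ be the reduced preimage of the boundary. The divisor $\operatorname{div}(\omega^n)+\Delta$ is effective and exceptional. Contracting it by (Exc) gives $Z$.

Finally, on a small open set the class of $\omega^n$ is nonzero, lies in $F^{2n}$, and is rational up to the factor $(2\pi i)^{2n}$. It therefore has nonzero image in $\operatorname{Gr}^W_{4n}$. This says that there is a corner. ∎

## 3. Twisted connections

A family of models has no algebraic connection in general. It does have a substitute, which depends on a trivialisation of some line bundles.

Let $\mathcal Z$ be normal and projective over a regular base, with a boundary $\mathcal B$, a relative Poisson bracket and line bundles $L_1,\dots,L_r$. Let $\delta$ be a derivation of the base and $g=(g_a)$ a tuple of functions on the base.

**Definition 3.1.** A *twisted connection* over $\delta$ with *velocity* $g$ assigns a regular derivation $D_\sigma$ to each local trivialisation $\sigma=(\sigma_a)$ of the $L_a$. This derivation lifts $\delta$, is tangent to $\mathcal B$, preserves the bracket, and satisfies
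$$D_{f\sigma}=D_\sigma+\sum_a g_a\,h_{f_a}. \tag{3.1}$$

Formula (3.1) also defines a rational derivation $D_\sigma$ for every rational trivialisation $\sigma$.

**Lemma 3.2.** *Let the base be a smooth connected variety or a formal disc. Suppose that its coordinate vector fields carry twisted connections and that one geometric fibre is a model. Then the family is formally locally a product, and every geometric fibre is a model. The class groups of the fibres form a local system, and if one $U_s$ is terminal then all are. Over a complex variety,*
$$\nabla_\delta[\omega]=2\pi i\sum_a g_a\,c_1(L_a) \tag{3.2}$$
*in the cohomology of the resolutions of the $U_s$.*

*Proof.* Taylor's formula for $D_\sigma$, applied to one coordinate at a time, gives a product decomposition that respects $\mathcal B$ and the bracket. So the family is flat and the functorial resolution is simultaneous. Discrepancies, residues and $\operatorname{Pic}(\widehat Z_s)$ are therefore constant.

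A line bundle on $\widehat Z_s$ has a power that descends to $Z_s$ exactly when it is numerically trivial over $Z_s$ [KM, 12.1.4]. The fibres of the resolution deform trivially, so $\mathbb Q$-factoriality is constant too.

The derivative of $[\omega]$ is represented by the Čech cocycle $\iota_{D_{f\sigma}-D_\sigma}\omega=\sum g_a\,d\log f_a$, which gives (3.2). ∎

The next result is a variant of [Ka1, Theorem 1.4], and the proof is Kaledin's.

**Proposition 3.3.** *Let $Z$ be a model over $k$ with line bundles $L_a$, and let $g\in k[[s]]^r$. There is a projective deformation of $Z$ over $k[[s]]$ with a twisted connection over $\partial_s$ of velocity $g$. It is unique up to an isomorphism that respects the connections and is the identity on $Z$.*

*Proof.* Each local trivialisation gives a product chart. By (3.1), the charts for $\sigma$ and $f\sigma$ differ by the flow of the $s$-dependent field $\sum g_ah_{f_a}$, starting from the identity at $s=0$. Modulo $s^{m+1}$, this flow depends only on $f$ modulo $s^m$.

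Suppose the deformation and its line bundles are known modulo $s^m$. The flows define gluing maps modulo $s^{m+1}$. They satisfy the cocycle condition because the transition functions do. The line bundles then extend because $H^2(\mathcal O)=0$.

Similarly, an isomorphism of deformations with line bundles modulo $s^m$ extends to the deformations modulo $s^{m+1}$ by matching product charts. It then extends to the line bundles because $H^1(\mathcal O)=0$.

An ample bundle also extends, so Grothendieck's existence theorem algebraises all the data. ∎

Twisted connections also make limits unique.

**Lemma 3.4.** *Let $R$ be a discrete valuation ring with uniformiser $s$ and a derivation $\delta$ such that $\delta s$ is a unit. Let $\mathcal Z,\mathcal Z'$ be families of models over $R$ with twisted connections. A birational map that respects the connections is an isomorphism at the generic points of the special fibres.*

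*Proof.* Let $v$ be the valuation of the special fibre of $\mathcal Z'$, and let $z$ be its centre on $\mathcal Z$. Choose $\sigma$ trivialising at $z$ and put $D=D_\sigma$. Then $D$ preserves $\mathcal O_z$. It also preserves $\mathcal O_v$, because multiplying $\sigma$ by powers of $s$ does not change $D$.

Let $f,f'\in\mathcal O_z$ have the same valuation $m$. Then $D^mf$ and $D^mf'$ are units of $\mathcal O_z$, and $f/f'$ has the same residue at $v$ as $D^mf/D^mf'$. So $z$ and $v$ have the same residue field. By dimension, $z$ is the generic point of the special fibre, and $\mathcal O_z=\mathcal O_v$. ∎

## 4. Symbols and periods

We now give an algebraic definition of the exponentiated periods, valid over any field.

**Definition 4.1.** Let $Z$ be a model over a field $F\supset\mathbb C$, with line bundles $L_a$. A *symbol structure* with *periods* $q_a\in F^*\otimes\mathbb Q$ assigns a symbolic form $\eta_\sigma\in\Omega^2_{F(Z)/\mathbb C}$ to each rational trivialisation $\sigma$, such that:

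- $\eta_\sigma$ restricts to $\omega$ relative to $F$;
- $\eta_{f\sigma}=\eta_\sigma+\sum d\log f_a\wedge d\log q_a$;
- $\eta_\sigma$ is regular along each prime divisor of $U$ at whose generic point $\sigma$ trivialises.

Only the forms $d\log q_a$ matter here, so the periods may be multiplied by constants.

Given a derivation $\delta$ of $F$, let $D_\sigma$ be its unique lift that is $\eta_\sigma$-orthogonal to the fibre directions. These lifts form a twisted connection with velocity $\delta\log q$:

- Formula (3.1) follows from the rule for $\eta_{f\sigma}$.
- $D_\sigma$ preserves $\omega$ because $\eta_\sigma$ is closed.
- Regularity may be checked in codimension one. It is clear on $U$. Along $B$ it holds because $\eta_\sigma$ is logarithmic and $\omega$ is nondegenerate as a logarithmic form.

Given a frame and a twisted connection, put $\rho(D)=\big((D_\sigma x_i/x_i)(p)\big)_i$, where $\sigma$ trivialises at $p$. This is independent of $\sigma$. The frame is *horizontal* if $\rho(D)=0$. Two twisted connections with the same velocity differ by a global vector field, so Lemma 2.1 gives:

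$(*)$ *A twisted connection over $\delta$ is determined by its velocity and a horizontal frame.*

For a symbol structure, the residue of $\eta_\sigma$ along $x_i=0$ is $d\log$ of a function, up to a rational factor. Near $p$ this function is a monomial in the other $x_j$ times a unit. Inverting the rational matrix of double residues gives $c\in(F^*\otimes\mathbb Q)^{2n}$ such that
$$\rho(D)=\delta\log c\quad\text{for every }\delta. \tag{4.1}$$

**Proposition 4.2.** *A marked model over an algebraically closed field $F$ has a symbol structure.*

*Proof.* The double residues of $\omega$ define a $\mathbb Q$-divisor $R_i$ on each $\widehat B_i$. It is homologically trivial by the residue theorem. By antisymmetry $\sum R_i=0$ as a cycle on $\widehat Z$.

By Lemma 2.3(2), the map from $\bigoplus\operatorname{Pic}^0(\widehat B_i)$ to the intermediate Jacobian of $H^3(\widehat Z)$ has finite kernel. Hence $R_i=\operatorname{div}\ell_i$ for some $\ell_i\in F(\widehat B_i)^*\otimes\mathbb Q$. The collection $(\ell_i)$ is a cycle in the Gersten complex, so it defines a class in $H^1(\widehat Z,\mathcal K_2)\otimes\mathbb Q$.

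Since $CH_0(\widehat Z)=\mathbb Z$, this group is generated by $\operatorname{Pic}(\widehat Z)\otimes F^*$, by decomposition of the diagonal [BS]. The rational Picard group is spanned by the $\widehat B_i$ and the $\operatorname{div}\sigma_a$. So there are constants $b_i,q_a$ such that
$$(\ell_i)+\sum\widehat B_i\otimes b_i+\sum\operatorname{div}(\sigma_a)\otimes q_a$$
is the tame symbol of an element of $K_2(F(Z))\otimes\mathbb Q$.

Let $\eta_\sigma$ be $d\log$ of this element, and define $\eta_{f\sigma}$ by the required rule. The regularity condition holds by construction. Relative to $F$, the form $\eta_\sigma$ has poles only on $\widehat B$ and has the same double residues as $\omega$. It equals $\omega$ by Lemma 2.3(1). ∎

In particular, if $Z$ is a positive model then $\operatorname{Spec}\mathcal O(U)$ is a multiplicative symplectic variety. For (M2) one filters by the order of pole along a Cartier multiple of $B^+$.

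## 5. Good reduction

This section shows that a family extends across any divisor along which its periods are units.

Let $S$ be a smooth quasi-projective complex variety with function field $F$. Let $Z$ be a dlt positive model over $F$, with a symbol structure whose periods are units on $S$.

Let $s$ be a local coordinate defining a prime divisor of $S$. Let $v$ be a divisorial valuation of $F(Z)$ above it, along which $\omega$ is nondegenerate as a relative logarithmic form. Since $\eta_\sigma$ is logarithmic, the lift $D_\sigma$ of $s\partial_s$ is a logarithmic vector field along $v$. It induces a derivation $\xi_v$ of the residue field of $v$. This is independent of $\sigma$, because the velocity $s\partial_s\log q$ vanishes at $s=0$.

**Definition 5.1.** Such a valuation is *central* if $\xi_v=0$.

Centrality is unaffected by finite extensions of $F$. If $v$ is central and $v(s)=1$, then the lift of $\partial_s$ is regular along $v$. So is the lift of every other regular vector field on $S$.

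**Proposition 5.2.** *After a finite extension of $F$, there is a central valuation with $v(s)=1$ above any given prime divisor of $S$.*

*Proof.* We work at the generic point of the divisor and extend $F$ freely.

1) Take a semistable log resolution. As boundary take the transform of $B$ and the horizontal exceptional divisors, and apply (Good). This gives a $\mathbb Q$-factorial dlt pair $(\mathcal Z,\mathcal B+Z_0)$ with reduced special fibre $Z_0$ and relatively $\mathbb Q$-trivial log canonical class.

So $\omega^n$ has the same order along all components of $Z_0$. This order is zero, because the residue of $\omega^n$ along a corner of the generic fibre is a nonzero constant. By (Link), every component $E$ of $Z_0$, with its adjunction boundary, has a corner.

The lifts $D_\sigma$ of $s\partial_s$ are therefore regular wherever $\sigma$ trivialises. Their restrictions glue to a vector field $\xi$ on $Z_0$.

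2) We claim that $\xi|_E$ is a rational multiple of the generator of a $\mathbb G_m$-action, possibly trivial. By Lemma 2.1 it lies in the Lie algebra of a torus, and this torus acts faithfully on the tangent space at a corner of $E$.

Let $z_0,\dots,z_{2n}$ be equations of the components of $\mathcal B+Z_0$ through that corner, and let $a_i$ be the value there of $D_\sigma z_i/z_i$. The vector $a$ is determined by two conditions. The sum of its entries over the components of $Z_0$ is $1$. And, for the matrix of double residues of $\eta_\sigma$, it is orthogonal to all vectors for which that sum is $0$. These are rational linear equations, so $a$ is rational. This proves the claim.

3) Let $Y_E\subset E$ be the source of this action, namely the fixed component whose normal coordinates all have positive eigenvalues. If the action is trivial, put $Y_E=E$.

Then $Y_E$ is a stratum of $\mathcal B+Z_0$. Indeed, for a nontrivial action $E$ is equivariantly birational to $E'\times\mathbb G_m$. Its invariant volume form has a pole along $E'\times\{0\}$. So this divisor is an lc place, and its centre is $Y_E$.

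4) We next find a stratum that is the source of every component containing it. The fibre $Z_0$ is Du Bois, so $H^1(Z_0,\mathcal O)=0$, as for the generic fibre [KK]. Hence $\xi$ lifts to an ample line bundle on $Z_0$.

Consider the eigenvalues of the lift on the fibres over the zeros of $\xi$. Apply a $\mathbb Q$-linear projection to $\mathbb Q$ to make them rational. On each component they are, up to a constant, the weights of an ample linearisation. With the right choice of sign, their maximum on $E$ is attained exactly on $Y_E$.

Among the sources on which the maximum over all of $Z_0$ is attained, choose one, $Y$, that is maximal for inclusion. If $E\supset Y$ then $Y\subset Y_E$, and so $Y=Y_E$.

5) At the generic point of $Y$ the pair has simple normal crossings. Let $z_1,\dots,z_m$ be equations of the components through $Y$, and let $a_i$ be the eigenvalue of $D_\sigma$ on $z_i$.

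Every $a_i$ is a positive rational number. This follows from step 4 when $z_i$ is a normal coordinate of $Y$ in some component of $Z_0$. The only other case is that $z_i$ defines the only component of $Z_0$ through $Y$, and then $a_i=1$.

Let $v$ be the monomial valuation with $v(z_i)=a_i$. It is an lc place, so $\omega$ is nondegenerate along it. The field $\xi$ vanishes on $Y$, so $D_\sigma$ acts on the associated graded ring of $v$ as multiplication by the degree. It is therefore zero on the residue field, and $v$ is central. Adjoining a root of $s$ makes its multiplicity one. ∎

We now assemble these valuations into a family.

**Definition 5.3.** A *good family* over $S$ is a projective morphism $\mathcal Z\to S$ of Fano type, with $\mathcal Z$ normal and $\mathbb Q$-factorial, such that:

- the generic fibre is a model with a symbol structure whose periods are units on $S$;
- for every local vector field on $S$, the lifts $D_\sigma$ are regular wherever $\sigma$ trivialises.

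We write $\mathcal B$ for the closure of the boundary and $\mathcal U=\mathcal Z\setminus\mathcal B$.

By Lemma 3.2, all fibres of a good family are models. Regularity is checked in codimension one. So a $\mathbb Q$-factorial birational contraction of a good family over $S$ is again good, provided it contracts no divisor outside $\mathcal B$.

**Proposition 5.4.** *Suppose that each prime divisor of $S$ has a central valuation of multiplicity one above it. Then $Z$ is the generic fibre of a good family whose vertical prime divisors are these valuations. One may arrange that a given ample divisor on $Z$ becomes semiample over $S$.*

*Proof.* Over a dense open set $S^\circ$, spread out $Z$ and its twisted connections. The proof of Lemma 3.4 shows that the given valuations over $S^\circ$ are the vertical divisors of this family.

Extend it to a projective log resolution $\mathcal W\to S$ containing the remaining central valuations. Since $(Z,B)$ is dlt, we may assume that the horizontal exceptional divisors have positive log discrepancy. Define $\Delta$ as follows:

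- the transform of $B$ and the horizontal exceptional divisors have coefficient $1$;
- the vertical divisors other than the given central ones have coefficient $\frac12$.

After further blowing up, all strata of $\lfloor\Delta\rfloor$ dominate $S$.

View $\omega^n$ as a rational section of $K_{\mathcal W/S}$, and let $G$ be a vertical prime divisor. Choose coordinates $y_1,\dots,y_m$ at the generic point of its image, with $y_1$ vanishing on the image. The form $\eta_\sigma^n\wedge d\log y_1\wedge dy_2\wedge\dots\wedge dy_m$ is logarithmic along $G$, so $\operatorname{ord}_G\omega^n\ge0$. Thus
$$M=\operatorname{div}(\omega^n)+\Delta$$
is effective. Its support consists of the horizontal exceptional divisors and the unwanted vertical ones.

By (Good) there is a good minimal model $\mathcal Z$ of $(\mathcal W,\Delta)$ over $S$, and only components of $M$ are contracted. The transform of $M$ is relatively nef and vertical. It contains the whole preimage of no prime divisor of $S$, so it vanishes by the negativity lemma [Bi, Lemma 3.3]. Hence $\mathcal Z$ has exactly the required prime divisors, and the $D_\sigma$ are regular on it.

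The pair $(\mathcal Z,\mathcal B)$ is dlt and all its lc places are horizontal. So the closure of $B-\epsilon B^++\epsilon B'$ shows that $\mathcal Z$ is of Fano type over $S$. By (Fano), a small modification makes the given ample divisor semiample. The generic fibre is then $Z$ itself. ∎

**Lemma 5.5.** *Let $\mathcal Z\to S$ be a good family with positive generic fibre. After a small modification, which is an isomorphism over the locus where $\mathcal B^+$ is already semiample, all fibres are positive. Then $\operatorname{Spec}_S\mathcal O(\mathcal U)$ is flat and of finite type, with fibres $\operatorname{Spec}\mathcal O(U_s)$.*

*Proof.* Make $\mathcal B^+$ semiample using (Fano). Kawamata–Viehweg vanishing for $(Z_s,B_s-\epsilon B_s^+)$ shows that the direct images of the Cartier multiples of $\mathcal B^+$ are locally free and commute with base change. ∎

## 6. The canonical family

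We can now construct the family over a torus.

Call a good family over a torus $T$ *complete* if the $L_a$ form a basis of $P$ on the fibres, and the $q_a$ form, up to constants, a basis of the rational characters of $T$. Matching $L_a$ with the dual basis identifies $P$ with the rational cocharacter space. Completeness is preserved by translations and isogenies, and we use both freely. In particular we assume that the components of $\mathcal B$ have irreducible fibres.

**Theorem 6.1.** *Every dlt positive model $Z$ over $\mathbb C$ is the fibre at $1$ of a complete family with positive generic fibre.*

*Proof.* The idea is to deform $Z$ in a single direction that is as irrational as possible.

1) Mark $Z$, and choose $\alpha_1,\dots,\alpha_r\in\mathbb C$ linearly independent over $\mathbb Q$. Let $\mathcal Z^{\rm tw}$ be the deformation over $\mathbb C[[t]]$ with velocity $\alpha$ given by Proposition 3.3, and give it a horizontal frame. Its fibre over $K=\overline{\mathbb C((t))}$ is a dlt positive model. By Proposition 4.2 this fibre has a symbol structure, with periods $q$.

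There are now two twisted connections over $\partial_t$. Contracting their difference with $\omega$ shows that
$$\sum(\alpha_a-\partial_t\log q_a)\,c_1(L_a)=0\quad\text{in }H^1(\Omega^1(\log\widehat B)).$$
By Lemma 2.3(2) we may therefore take $q_a=e^{\alpha_at}$. These functions are algebraically independent.

The two connections now differ by a combination of fields $h_u$. So the vector $\partial_t\log c$ of (4.1) lies in the span of the vectors $\rho(h_u)$, which are rational. It follows that, modulo constants, $c$ lies in their rational span tensored with $K^*$. Adding forms $d\log u\wedge d\log b$ with $b\in K^*\otimes\mathbb Q$ to $\eta$, we may assume that $c$ is constant. The frame is then horizontal for *every* derivation of $K$.

2) Let $F_0=\overline{\mathbb C(q)}\subset K$, and spread out the data over a smooth $F_0$-variety. Its vector fields have velocity zero, so they lift to global vector fields preserving the boundary, the form and the frame. The family is therefore isotrivial. Restricting to a general closed fibre shows that the marked framed model is defined over $F_0$. It has a symbol structure there with periods $q$ and horizontal frame.

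By rigidity the marked framed model descends to its field of moduli $F$, a finite extension of $\mathbb C(q)$. Call it $Z_F$. By $(*)$, all Galois conjugates of the symbol structure have the same twisted connections. Their average is a symbol structure over $F$ with these connections, since the trace of a symbolic form is symbolic (use the norm on $K_2$).

3) We show that $F$ is unramified over every prime divisor of the torus $T_0$ with coordinates $q_a$. Choose an invariant vector field $\partial$ on $T_0$ transverse to the divisor. The completed strict local ring is $k[[y]]$, with $\partial k=0$ and $\partial y=1$.

Apply Propositions 5.2 and 5.4 near a divisor lying above this one. They extend $Z_F$ to a family over $k[[s]]$, where $s^e=y$. This family has a twisted connection over $\partial_s$ of velocity $es^{e-1}\partial\log q$. By uniqueness in Proposition 3.3, it is the pullback of the deformation of its special fibre over $k[[y]]$ with constant velocity $\partial\log q$. The frame is horizontal, so it is also a pullback.

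Thus the marked framed model is defined over $k((y))$. Inertia therefore fixes its isomorphism class, which means that $F$ is unramified.

By rigidity, the isomorphism between $Z_F$ and the generic fibre of this family over $k[[y]]$ is defined over $k((y))$. So the central valuation already has multiplicity one over $F$.

4) By purity, the normalisation $T$ of $T_0$ in $F$ is finite étale over $T_0$. So it is a torus. Proposition 5.4 gives a complete family $\mathcal Z\to T$. We arrange that the extension of an ample divisor on $Z$ is semiample.

The inclusion $F\subset K$ lifts the arc $q=e^{\alpha t}$ to $T$, and we take its initial point as the origin. By rigidity and $(*)$, the pullback of $\mathcal Z$ to the arc has the same generic fibre and connection as $\mathcal Z^{\rm tw}$. By Lemma 3.4 the two agree in codimension one.

The semiample divisor then defines a morphism from the pullback to $\mathcal Z^{\rm tw}$. On special fibres this is a birational morphism between $\mathbb Q$-factorial varieties of equal Picard number, hence an isomorphism. ∎

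**Theorem 6.2.** *Let $\mathcal Z\to T$ and $\mathcal Z'\to T'$ be complete families. After isogenies, every isomorphism of their fibres at $1$ extends to an isomorphism in codimension one of the families. It covers the isomorphism of tori induced by the isomorphism of the spaces $P$.*

*Proof.* Change bases, and modify the $L_a$ by boundary divisors, so that the markings correspond. After isogenies we may then assume that $T=T'$ and $q=q'$.

After another isogeny a chosen corner extends to a section, with a frame. The functions $c$ of (4.1) are units on $T$, because the connections are regular. A further isogeny extracts the necessary roots of them. So both families have horizontal frames, which we may take to agree at $1$.

Pull both families back to a Zariski dense arc $q=e^{\alpha t}$. Proposition 3.3 gives an isomorphism extending the given one, and it respects the horizontal frames. By rigidity, its generic fibre is defined over $\mathbb C(T)$. By $(*)$ it respects the twisted connections over every derivation. Now apply Lemma 3.4 at each prime divisor of $T$. ∎

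**Lemma 6.3.** *In a complete family, the interior of the geometric generic fibre contains no complete curve.*

*Proof.* Such a curve $C$ would spread out over a variety dominating $T$, and we may lift it to the resolution. The integral of $\omega$ over it is identically zero. So (3.2) gives $L_a\cdot C=0$ for all $a$. Also $B_i\cdot C=0$ for all $i$. These classes span the class group, contradicting projectivity. ∎

*Proof of Theorem 1.2.* Combine Lemma 2.4, Theorem 6.1 and Lemma 5.5, and put $\mathcal X=\operatorname{Spec}\mathcal O(\mathcal U)$. Its fibres are multiplicative by the remark after Proposition 4.2. The period formula is (3.2). By Lemma 6.3, the morphism $\mathcal U\to\mathcal X$ is an isomorphism over a general point of $T$. ∎

## 7. Flops and reflection isomorphisms

It remains to show that $\mathcal X$ does not depend on the compactification. The same argument produces the reflections.

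**Proposition 7.1.** *Let $\mathcal Z\to T$ be a complete family whose fibre $Z$ at $1$ is of Fano type. Let $f:Z\to\overline Z$ be the birational contraction of an extremal ray, spanned by a curve $C$.*

1. *If $f$ contracts a boundary divisor, then $\overline Z$ is the fibre at $1$ of a complete family. If $f$ is small, the same holds for its flop. In both cases $\mathcal O(\mathcal U)$ and the identification of $P$ with the cocharacter space are unchanged.*
2. *Suppose that $Z$ is positive and that $f$ contracts a divisor $E\not\subset B$, with $B^+\cdot C=0$. Then $Z$ is the fibre at $1$ of a second complete family with the same ring $\mathcal O(\mathcal U)$. The two identifications of $P$ with the cocharacter space differ by*
$$s_E(L)=L-2\,\frac{L\cdot C}{E\cdot C}\,E. \tag{7.1}$$

*Proof.* Every rational divisor class on $Z$ extends to $\mathcal Z$. Let $A$ be the pullback of an ample divisor on $\overline Z$. By vanishing, its extension is semiample near $1$, and defines a contraction $\mathbf f$ with fibre $f$.

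Choose a divisor $G$ with $G\cdot C<0$. Let $\mathcal Z^+$ be a minimal model over $T$ of the extension of $A+\epsilon G$. Near $1$ it is the target of $\mathbf f$ or the flop of $\mathbf f$.

If $f$ contracts $B_i$, then $\mathbf f$ contracts $\mathcal B_i$, since intersection numbers are constant. This proves the first case.

In the other cases $\mathbf f$ is small. This is clear if $f$ is small. In case (2), a divisorial $\mathbf f$ would contract complete curves in the interior of the generic fibre, contradicting Lemma 6.3. So $\mathcal Z^+$ is a complete family with the same ring $\mathcal O(\mathcal U)$. Its fibre $Z^+$ at $1$ maps birationally to $\overline Z$. By Lemma 3.2, $Z^+$ has the same class group rank and the same number of boundary components as $Z$.

If $f$ is small, it follows that $Z^+\to\overline Z$ is small. So $Z^+$ is the flop of $f$.

In case (2), it follows that $Z^+\to\overline Z$ extracts one crepant divisor, which meets the interior. Since $U$ is terminal, that divisor is $E$. Hence $Z^+=Z$.

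The two families have the same generic class group. Comparing their specialisation maps gives an automorphism $w$ of the lattice $\operatorname{Cl}(Z)/\text{torsion}$. It fixes classes pulled back from $\overline Z$. It is the identity modulo $E$, because the flop is an isomorphism near $Z\setminus E$. Thus $w(E)=(\det w)E=\pm E$.

The flop changes the extension of the class $E$ from relatively anti-ample to relatively ample. So the sign is negative, and $w=s_E$. ∎

*Proof of Theorem 1.3(1).* Let $Z$ and $Z'$ be the fibres of the complete families at the two given points. Using $\varphi$, regard them as positive models of the same affine variety. By Lemma 2.4 there is a dlt positive model $Z''$ containing the boundary divisors of both. By Theorem 6.1 it lies in a complete family.

The map $Z''\dashrightarrow Z$ is a birational contraction, and it contracts only boundary divisors. By (Fano) it factors into flops and divisorial contractions. Proposition 7.1(1) transforms the family of $Z''$ into a complete family with fibre $Z$, without changing $\mathcal O(\mathcal U)$. Theorem 6.2 identifies this ring with $\mathcal O(\mathcal X)$, after an isogeny. The same argument applies to $Z'$. ∎

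*Proof of Theorem 1.4.* Start with a positive model of $X$, and run a minimal model program for $E$ over the compactification of $X$ defined by $B^+$. After finitely many flops it contracts $E$. Apply Proposition 7.1(1) to the flops and Proposition 7.1(2) to the contraction. Theorem 6.2 then gives $\mathcal X\cong s_E^*\mathcal X$. ∎

*Proof of Theorem 1.3(2).* First consider a projective family of positive models over a small disc, in which the pair is locally a product. The bundles $L_a$ on the central fibre extend to it.

Contraction with $\omega$ turns the Kodaira–Spencer class into a class in $H^1$ of the sheaf of reflexive logarithmic one-forms. On the central fibre this group injects into $H^1(\widehat Z,\Omega^1(\log\widehat B))$, by (Ext) and the Leray spectral sequence. By Lemma 2.3(2) and Nakayama's lemma, the class is therefore $\sum g_ac_1(L_a)$ for holomorphic functions $g_a$.

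So the local lifts of $\partial_s$ can be chosen to satisfy (3.1). The Lie derivative of $\omega$ along them is a global logarithmic form with zero double residues, and so vanishes. Hence they form a twisted connection.

By Proposition 3.3, the family is formally the pullback of a complete family along $q=\exp\int g$. (Every positive model lies in a complete family, by the proof of part (1).) Artin approximation, applied to the space of polarised isomorphisms, gives the same statement over a smaller disc.

This proves the assertion for short paths. Part (1) allows us to concatenate them. ∎

## 8. Wild character varieties and multiplicative quiver varieties

Finally we check (M1) and (M2) for the spaces of [B1, B2].

### 8.1. Words

Regard all the groups involved as groups of matrices. Put
$$\kappa(g,h)=\operatorname{Tr}(g^{-1}dg\wedge dh\,h^{-1}),\qquad \kappa(g_1,\dots,g_m)=\sum_j\kappa(g_1\cdots g_{j-1},g_j).$$
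Then $\kappa$ is a group two-cocycle.

The two-form of a fission space [B1, (9)] can be written as $-\frac12\kappa(C^{-1},hS_{2r},S_{2r-1},\dots,S_1,C)$. Its moment map consists of the product of this word and the one-letter word $h^{-1}$. Fusion concatenates words.

The spaces in Theorem 1.5 are built from fission spaces by fusion and reduction. So each is the affine quotient, by a reductive group, of a variety $M$ of the following kind. The points of $M$ are collections of *letters* $g_j$, arranged in words whose products are $1$. Each letter is subject to one of three constraints:

1. it is a given constant;
2. it lies in the unipotent radical of a parabolic subgroup;
3. it belongs to a pair $(p,\pi(p)^{-1})$, where $p$ lies in a parabolic subgroup with Levi projection $\pi$.

The third case includes pairs $(g,g^{-1})$. The group acts by left and right multiplications on the letters. The symplectic form pulls back to $-\frac12\sum\kappa$, summed over the words.

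### 8.2. The form is symbolic

For local systems on punctured surfaces this is due to Fock–Goncharov [FG]. Here is a general argument.

Let $F\supset\mathbb C$ be a field, and let $Q$ be the quotient of $\Omega^2_{F/\mathbb C}$ by the symbolic forms. The group
$$H_2(\mathrm{GL}_\infty(F),\mathbb Z)=\Lambda^2F^*\oplus K_2(F)$$
is generated by commuting pairs of diagonal matrices, on which $\kappa$ is symbolic. Since $Q$ is divisible, there is a function $\beta:\mathrm{GL}_\infty(F)\to Q$ with
$$\kappa(g,h)=\beta(gh)-\beta(g)-\beta(h)\quad\text{in }Q.$$

The function $\beta$ is invariant under conjugation by constant matrices, and it is a homomorphism on upper triangular matrices. On those matrices it therefore factors through the determinant. After subtracting a homomorphism, we may assume that $\beta$ vanishes on every Borel subgroup defined over $\mathbb C$.

Then $\beta$ vanishes on letters of the first two kinds. Also $\beta(p)+\beta(\pi(p)^{-1})=0$, because a Levi subalgebra is orthogonal to the nilradical and $\kappa(g,g^{-1})=0$. So at any $F$-point of $M$,
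$$\sum\kappa=-\sum_j\beta(g_j)=0\quad\text{in }Q.$$
Choose such a point above the generic point of $X$, with $F$ finite over $\mathbb C(X)$, and take the trace. This proves (M1).

### 8.3. The bracket is quadratic

The calculation below uses the Lagrangian subalgebras that appear in the work of Li-Bland–Ševera [LS].

Filter functions by their degree in the entries of the $g_j^{\pm1}$. The induced filtration on $\mathcal O(X)$ has finitely generated Rees algebra, since the group is reductive.

Consider a word $g_1\cdots g_m=1$. A tangent vector $v$ to this equation can be written as
$$v(g_j)=g_ju_j-u_{j-1}g_j,$$
with Lie algebra elements $u_j$ indexed cyclically. Put $\theta_j=g_j^{-1}dg_j$ and $\bar\theta_j=dg_j\,g_j^{-1}$. The definition of $\kappa$ gives
$$\iota_v\omega=-\tfrac12\sum_j\operatorname{Tr}(u_{j-1}\bar\theta_j+u_j\theta_j).$$
One $u_j$ in each word can be chosen freely. Changing it adds to this expression an arbitrary multiple of the differential of that word's equation.

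Let $f$ be an invariant function of degree at most $a$. Write
$$df=\sum\operatorname{Tr}(f_j^+\theta_j)=\sum\operatorname{Tr}(f_j^-\bar\theta_j).$$
The $f_j^\pm$ also have degree at most $a$. Put $e_j^-=u_{j-1}+f_j^-$ and $e_j^+=u_j+f_j^+$.

At a stable point, $v$ lifts the Hamiltonian field of $f$ exactly when the $u_j$ can be chosen so that two conditions hold. The vector $(g_je_j^+-e_j^-g_j)_j$ must be tangent to the constraints. The covector $\sum\operatorname{Tr}(e_j^-\bar\theta_j+e_j^+\theta_j)$ must be conormal to them. Writing $\mathfrak p$ for the parabolic subalgebra, these conditions are, in the three cases:

1. $ge^+=e^-g$, with $g$ constant;
2. $e^\pm\in\mathfrak p$ and $\pi(e^+)=\pi(e^-)$;
3. $e^\pm\in\mathfrak p$ for the letter $p$, and its partner has $\tilde e^{\,\mp}=\pi(e^\pm)$.

This is a linear system for the $u_j$ with *constant* coefficients, whose right-hand side is linear in the $f_j^\pm$. It is solvable at every stable point. So one solution is given by fixed linear combinations of the entries of the $f_j^\pm$.

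The resulting vector field raises degrees by at most $a$. This proves (M2). For generic parameters the varieties are symplectic manifolds or orbifolds [B1, B2], so they have symplectic singularities. Theorem 1.5 follows. ∎

### 8.4. Varying the parameters

*Proof of Corollary 1.6.* Let $S$ be the open set of generic parameters in a component of $\{q^d=1\}$, and let $\mathcal M\to S$ be the smooth affine family of quiver varieties. Let $L_a$ be the tautological line bundles for a basis of $d^\perp$, and let $q_a$ be the dual coordinates on $S$.

Restrict the quasi-Hamiltonian two-form to $\mu^{-1}(S)$. By the moment map axiom, adding $\sum d\log\sigma_a\wedge d\log q_a$ makes it descend to $\mathcal M$. Depending on conventions the $L_a$ may have to be dualised, but the sign is the same for all graphs.

The resulting form $\eta_\sigma$ is regular wherever $\sigma$ trivialises. It is symbolic by §8.2, since $\beta$ also vanishes on the variable scalar letters $q_i^{-1}$.

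Pass to a smooth variety $S'$, proper and generically finite over $S$, over whose function field the generic fibre has a dlt positive model. The $\eta_\sigma$ form a symbol structure on this model. The fibres of $\mathcal M_{S'}$ over prime divisors of $S'$ are central of multiplicity one, because the $\eta_\sigma$ are regular there.

By Proposition 5.4 and Lemma 5.5, $\mathcal M_{S'}$ is therefore the affine family attached to a good family of positive models. Formula (3.2) and Theorem 1.3(2) give
$$\mathcal M(\Gamma,qe^\lambda,d)\cong X(\pm c(\lambda)),\qquad X=\mathcal M(\Gamma,q,d),$$
for small $\lambda$. By Theorem 1.3(1) this continues along any path in $S$. Every $\lambda$ with $qe^\lambda\in S$ is reached in this way, since $S$ is Zariski open. Applying Theorem 1.3(1) to $\varphi$ finishes the proof. ∎

## References

[Bi] C. Birkar, *Existence of log canonical flips and a special LMMP*, Publ. Math. IHÉS 115 (2012).

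[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BS] S. Bloch and V. Srinivas, *Remarks on correspondences and algebraic cycles*, Amer. J. Math. 105 (1983).

[B1] P. Boalch, *Geometry and braiding of Stokes data; fission and wild character varieties*, Ann. of Math. 179 (2014).

[B2] P. Boalch, *Global Weyl groups and a new theory of multiplicative quiver varieties*, Geom. Topol. 19 (2015).

[BP] P. Boalch and R. Paluba, *Symmetric cubic surfaces and $G_2$ character varieties*, J. Algebraic Geom. 25 (2016).

[FG] V. Fock and A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[GKKP] D. Greb, S. Kebekus, S. Kovács and T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).

[GHK] M. Gross, P. Hacking and S. Keel, *Moduli of surfaces with an anti-canonical cycle*, Compos. Math. 151 (2015).

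[HX] C. Hacon and C. Xu, *Existence of log canonical closures*, Invent. Math. 192 (2013).

[Ka1] D. Kaledin, *On the coordinate ring of a projective Poisson scheme*, Math. Res. Lett. 13 (2006).

[Ka2] D. Kaledin, *Normalization of a Poisson algebra is Poisson*, Proc. Steklov Inst. Math. 264 (2009).

[Ko] J. Kollár, *Singularities of the minimal model program*, Cambridge Univ. Press, 2013.

[KK] J. Kollár and S. Kovács, *Log canonical singularities are Du Bois*, J. Amer. Math. Soc. 23 (2010).

[KM] J. Kollár and S. Mori, *Classification of three-dimensional flips*, J. Amer. Math. Soc. 5 (1992).

[KX] J. Kollár and C. Xu, *The dual complex of Calabi–Yau pairs*, Invent. Math. 205 (2016).

[LS] D. Li-Bland and P. Ševera, *Symplectic and Poisson geometry of the moduli spaces of flat connections over quilted surfaces*, arXiv:1304.0737.

[Lu] W. Lutz, *A generic Torelli theorem for certain log Calabi–Yau threefolds*, arXiv:2412.06925.

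[Ma] E. Markman, *Modular Galois covers associated to symplectic resolutions of singularities*, J. Reine Angew. Math. 644 (2010).

[MPS] M. Matviichuk, B. Pym and T. Schedler, *A local Torelli theorem for log symplectic manifolds*, arXiv:2010.08692.

[Na1] Y. Namikawa, *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011).

[Na2] Y. Namikawa, *Poisson deformations of affine symplectic varieties II*, Kyoto J. Math. 50 (2010).

[Su] T. Su, *Log Calabi–Yau compactifications of relative character varieties*, arXiv:2611.39056.

[Te] M. Temkin, *Functorial desingularization over $\mathbb Q$: boundaries and the embedded case*, Israel J. Math. 224 (2018).

[Ve] M. Verbitsky, *Mapping class group and a global Torelli theorem for hyperkähler manifolds*, Duke Math. J. 162 (2013).
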